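\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\cW}{\mathcal W}\newcommand{\cV}{\mathcal V}
\newcommand{\be}{\beta}\newcommand{\om}{\omega}
\newcommand{\ddc}{dd^c}\newcommand{\reg}{\mathrm{reg}}\newcommand{\FS}{\mathrm{FS}}
\newcommand{\bPhi}{\overline\Phi}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
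\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{Small angle limits of K\"ahler--Einstein edge metrics\\ on torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the small angle limit of positively curved K\"ahler--Einstein edge metrics on every asymptotically log Fano manifold whose Calabi--Yau fibration has general fiber $(\CC^\star)^k$. Neither symmetry nor stability of the base is assumed. The limit is a finite quotient of the product of a K\"ahler--Einstein Fano variety with a convex body. The Fano variety is the K-polystable degeneration of a cover of the base, and it can be singular even when the base is smooth. This extends a theorem of Rubinstein--Zhang on Hirzebruch surfaces to all dimensions and all $k$.
\end{abstract}

\section{Introduction}

Cheltsov--Rubinstein \cite{CR} conjectured that positively curved K\"ahler--Einstein metrics with cone singularities open up into non-compact Calabi--Yau fibrations as their angles shrink to zero. Rubinstein--Zhang \cite{RZ} confirmed this on Hirzebruch surfaces, where the metrics can be written down. In this article we find the limit whenever the fibers are cylinders $(\CC^\star)^k$. It turns out that the complex structure of the base may jump in the limit.

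Let $X$ be a projective manifold of dimension $n\ge2$ and let $D=\sum D_i\ne0$ be a simple normal crossing divisor. For $\be_i\in(0,1)$ put
$$
L=-K_X-D,\qquad L_\be=L+\sum\be_iD_i,\qquad |\be|=\sum\be_i .
$$
Suppose $L_\be$ is ample. A \emph{K\"ahler--Einstein edge} (KEE) metric is a K\"ahler metric $\om$ on $X\setminus D$ that is quasi-isometric near $D$ to the flat model with angle $2\pi\be_i$ along $D_i$, extends to a current in $2\pi c_1(L_\be)$ with continuous potentials, and satisfies $\Ric\om=\om+2\pi\sum(1-\be_i)[D_i]$. Throughout, $\om_j$ is a sequence of KEE metrics whose angles $\be(j)$ tend to zero. In particular, $(X,D)$ is asymptotically log Fano. The basepoint-free theorem gives a morphism
$$
\pi:X\to Y,\qquad L=\pi^*L_Y,
$$
with connected fibers, where $Y$ is normal and $L_Y$ is ample. We assume $L\not\sim0$, and write $m=\dim Y\ge1$ and $k=n-m$. The prediction reads as follows; see \cite[Conjecture 1.11]{CR} and, for surfaces, \cite[Conjecture 1.1]{RZ}.

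\begin{conjecture}\label{conj}
In a suitable sense, $\om_j$ converges to a generalized K\"ahler--Einstein metric on $X\setminus D$ that is Calabi--Yau along the general fibers of $\pi$. If $n=2$, the limit is a fibration by cylinders over $\PP^1$.
\end{conjecture}

The main theorem of \cite{RZ} treats a Hirzebruch surface with two disjoint sections. Ji--Rubinstein--Zhang \cite{JRZ} extended it to $\PP^1$-bundles over $\PP^{n-1}$. Both articles rely on the Calabi ansatz. Biquard--Guenancia \cite{BG} settled the case in which $Y$ is a point and $D$ is smooth. The existence of the metrics on surfaces is studied in \cite{CR,Fu2,Jin}. For smooth $D$, Fujita--Liu--S\"u\ss--Zhang--Zhuang \cite{FLSZZ} showed that existence for all small angles forces the base to be K-semistable. A K-semistable base need not carry a K\"ahler--Einstein metric, so in general there is no candidate for the limit on $Y$ itself.

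Our only hypothesis is that the fibers are cylinders, in the following sense:
\begin{equation}\label{T}
\hbox{\it the general fiber $F$ of $\pi$ is a toric manifold and $D|_F$ is its toric boundary.}
\end{equation}
This is automatic when $k=1$. The torus need not act on $X$, and the special fibers are arbitrary.

The limit is built from three pieces of data. The first is the finite monodromy group $\Gamma\subset GL(k,\ZZ)$ of the fan of $F$. The second is the corresponding normal Galois cover $V\to Y$. It is a Fano variety, namely the anticanonical model of any minimal stratum of $D$ (\S\ref{ss:strata}). The third is the moment polytope of $L_\be|_F$,
$$
P_\be=\{x\in\RR^k:\langle x,\mathbf e\rangle\ge-\be_i\ \hbox{ for each primitive ray generator $\mathbf e$ belonging to $D_i$}\}.
$$
Choose $\Lambda_j\in GL(k,\RR)$ commuting with $\Gamma$ such that
\begin{equation}\label{P}
P_j:=(\Lambda_j^{T})^{-1}P_{\be(j)}\quad\hbox{converges to a convex body }P.
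\end{equation}
This is always possible along a subsequence, by making the John ellipsoid of $P_j$ a unit ball. If $\be_i(j)/|\be(j)|\to b_i>0$ for all $i$, one can take $\Lambda_j=|\be(j)|$ and $P=P_b$.

\begin{theorem}\label{main}
Let $\om_j$ be KEE metrics on $(X,D)$ with angles tending to zero, and assume \eqref{T} and \eqref{P}. Then:

\smallskip\noindent
$\bullet$ The variety $V$ is K-semistable and the barycenter of $P$ is the origin. Denote by $V_\infty$ the $\Gamma$-equivariant K-polystable degeneration of $V$, by $\om_\infty$ (or $g_\infty$) its $\Gamma$-invariant K\"ahler--Einstein metric, and by $f$ the convex solution of
\begin{equation}\label{f}
\det D^2f=|P|\,e^{-f},\qquad \nabla f(\RR^k)=\operatorname{int}P,\qquad \nabla f(0)=0 .
\end{equation}

\smallskip\noindent
$\bullet$ With their normalized volumes, the spaces $(X,\om_j)$ converge in the measured Gromov--Hausdorff sense to the metric completion of
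$$
\big(V_\infty^{\reg}\times\RR^k,\ g_\infty+\tfrac12D^2f\big)\big/\Gamma ,
$$
with measure proportional to $\om_\infty^m\otimes e^{-f}dt$.

\smallskip\noindent
$\bullet$ Along a subsequence there are pluri-anticanonical embeddings of $V$ converging to $V_\infty$, and a dense Zariski open set $\Omega\subset V_\infty$, such that
$$
\om_j\longrightarrow\om_\infty+\sqrt{-1}\partial\bar\partial f(\zeta+\bar\zeta)\qquad\hbox{in }C^\infty_{\rm loc}(\Omega\times\CC^k).
$$
Here $\zeta=\Lambda_j\log w$, and $w\in(\CC^\star)^k$ are suitably centered local fiber coordinates. In particular, if $\Lambda_j=|\be(j)|$, then the fibers over $\Omega$, rescaled by $|\be(j)|^{-2}$ and based at $\zeta+\bar\zeta=t$, converge smoothly to the flat cylinder
$$
\Big((\CC^\star)^k,\ \sqrt{-1}\sum f_{ab}(t)\frac{dw_a}{w_a}\wedge\frac{d\bar w_b}{\bar w_b}\Big),
$$
and $(X,|\be(j)|^{-2}\om_j)$ converges in the pointed smooth sense to its product with $\CC^m$.
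\end{theorem}

For one-dimensional fibers no hypothesis remains. We write $\widehat V_\infty$ for the metric completion of $(V^{\reg}_\infty,g_\infty)$.

\begin{corollary}\label{rankone}
Suppose $(K_X+D)^{n-1}\not\equiv0$, and let $\om_j$ be KEE metrics with angles tending to zero. Then $D$ is smooth and has at most two components. If it has two, then $\be_1(j)/\be_2(j)\to1$ and $(X,\om_j)$ converges to $\widehat V_\infty\times[0,\pi]$. If it has one, the limit is $(\widehat V_\infty\times[0,\pi])/\ZZ_2$, where $\ZZ_2$ reflects the interval. For $n=2$, the space $\widehat V_\infty$ is the unit sphere, and Conjecture \ref{conj} holds in the sense of the third statement of Theorem \ref{main}.
\end{corollary}

\begin{proof}
We have $m\ge n-1$, and by Lemma \ref{strata} every stratum of $D$ dominates $Y$. Hence $k=1$ and $D$ is smooth. Since $-K_F=D|_F\neq0$, the fiber is $\PP^1$ with two marked points, and \eqref{T} holds. Thus $P_\be=[-\be_1,\be_2]$, where $\be_2:=\be_1$ and $\Gamma=\{\pm1\}$ if $D$ is connected. Take $\Lambda_j=(\be_1+\be_2)/2$. By Theorem \ref{main}, every limit point of $P_j$ is $[-1,1]$. So $f=2\log(2\cosh(t/2))$, and $(\RR,\frac12f''dt^2)$ has length $\pi$.
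\end{proof}

\begin{remark}
On the Hirzebruch surface $\FF_d$, $d\ge1$, this corrects one assertion of \cite[Theorem 1.2]{RZ}. The tensors do converge to the pull-back of a round metric on $\PP^1$, but the Gromov--Hausdorff limit is not $\PP^1$. In the notation and normalization of that article, the distance between the two sections is $\int_1^Td\tau/\sqrt{2\varphi}$, which tends to $\pi\sqrt{d/2}$.
\end{remark}

The next result shows that the first statement of Theorem \ref{main} is sharp, and that $V_\infty$ cannot be replaced by $V$.

\begin{corollary}\label{converse}
A Fano manifold is K-semistable if and only if it is a component of a smooth divisor $D$ in some $X$ such that $(X,D)$ admits KEE metrics with angles tending to zero.
\end{corollary}

For example, a general Fano threefold in family 2.26 is K-semistable, while no smooth member of that family is K-polystable \cite{ACC}. In this case $V_\infty$ is singular.

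We do not treat non-toric fibers, nor the bubbles that form near the singular fibers.

\subsection{Organization}

Section \ref{s:fib} introduces logarithmic coordinates on the fibration. In Section \ref{s:Ein} we average the Einstein equation over tori and integrate it along the fibers. The outcome is a subsolution of the K\"ahler--Einstein equation on $V$, and a comparison of volumes forces it to be almost a solution (Proposition \ref{key}). This step needs no model metric on the base, which is why no stability assumption enters. Section \ref{s:base} constructs $V_\infty$. Section \ref{s:lim} contains the proofs of Theorem \ref{main} and Corollary \ref{converse}.

\section{Descriptions of the fibration}\label{s:fib}

We usually drop the index $j$, and discard finitely many $j$ without comment. Constants $C,c>0$ are independent of $j$, while $C_j$ may depend on it. We put $\ddc=\sqrt{-1}\partial\bar\partial$ and write Hermitian metrics additively, as weights. A weight $\psi$ on an anticanonical bundle defines a measure $e^{-\psi}$.

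We use two standard facts about a plurisubharmonic (psh) weight $\psi$ on an ample class that is smooth on a Zariski open set $U$. First, its Monge--Amp\`ere mass on $U$ is at most that of a bounded weight \cite{BEGZ}. Second, if $\psi$ is bounded and $\ddc\psi>0$ on $U$, then the complement of $U$ has zero capacity. Indeed, let $u$ be $\ddc\psi$-psh, smooth on $U$, with logarithmic poles along the complement. Then the cut-off functions $\vartheta(u/R)$ have Dirichlet energy $O(1/R)$ and Laplacian $O(1/R)$ in $L^1$.

\subsection{Two uniform estimates}

Let $s_i$ be the section defining $D_i$. On $X\setminus D$ we have $\om=\ddc\Phi$, where $\Phi$ is a weight on $L$ and $\Phi+\sum\be_i\log|s_i|^2$ is a continuous psh weight on $L_\be$. The Einstein equation says that $\mu:=\om^n/\int\om^n$ is proportional to $e^{-\Phi}$, a volume form with logarithmic poles along $D$. Put $\alpha=1/(n+2)$.

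\begin{lemma}\label{alpha}
The space $(X,\om,\mu)$ is $\mathrm{RCD}(1,2n)$. Moreover:

{\rm(i)} $\Var_\mu h\le\int|\nabla h|^2d\mu$ for every bounded $h$ that is locally Lipschitz on a dense Zariski open set;

{\rm(ii)} $\int e^{-\alpha v}d\mu\le C$ for every $\om$-psh function $v$ with $\sup v=0$.
\end{lemma}

\begin{proof}
By \cite{Da}, $(X,\om)$ is a non-collapsed limit of smooth manifolds with some lower Ricci bound. So it has the Sobolev-to-Lipschitz property, $W^{1,2}$ embeds compactly in $L^2$, and eigenfunctions are Lipschitz. As $D$ has zero capacity and $\Ric\om=\om$ off $D$, Honda's criterion \cite{Ho} gives $\mathrm{RCD}(1,2n)$. Statement (i) is the resulting Poincar\'e inequality.

The heat kernel at time one is bounded below by some $c(n)>0$ \cite{JLZ}. Since $\Delta v\ge-2n$ weakly, for bounded $v$ we get $0=\sup v\le c(n)\int v\,d\mu+2n$. By truncation, $\int|v|\,d\mu\le C$ in general. Next, $\om$ minimizes the Ding functional \cite{Bo,BBEGZ}. For $u=\max(v,-M)$ this means
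$$
\log\int e^{-u}d\mu\le\frac1{(n+1)\int\om^n}\sum_{i=0}^n\int(-u)(\om+\ddc u)^i\wedge\om^{n-i}\le\frac{C+nM}{n+1}.
$$
Hence $\mu\{v\le-M\}\le Ce^{-M/(n+1)}$, and (ii) follows.
\end{proof}

Part (ii) is a uniform analytic version of the bound on the $\alpha$-invariant in \cite{FO}.

\subsection{The strata of the boundary}\label{ss:strata}

The next lemma does not use \eqref{T}. It contains Fujita's theorem \cite{Fu1} that $L$ is not big.

\begin{lemma}\label{strata}
Every stratum of $D$ dominates $Y$. In particular $k\ge1$.
\end{lemma}

\begin{proof}
Otherwise some nonzero $\tau\in H^0(Y,pL_Y)$ vanishes on a stratum, given near a general point by $z_1=\dots=z_l=0$. The function $v=\frac1p\log|\tau|^2-\Phi$ is $\om$-psh. Near that point the density of $e^{-\alpha v}\mu$ is at least
$$
C_j^{-1}\big(\max_{i\le l}|z_i|\big)^{-2\alpha/p}\prod_{i\le l}|z_i|^{2\be_i-2}.
$$
This is not integrable once $|\be|\le\alpha/p$, which contradicts Lemma \ref{alpha}.
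\end{proof}

From now on assume \eqref{T}, and let $B$ be a minimal stratum of $D$. By Lemma \ref{strata} it corresponds to a $\Gamma$-orbit of maximal cones of the fan of $F$. The rays of a cone belong to distinct components $D_i$, because each $D_i$ is smooth. So an element of $\Gamma$ that preserves a maximal cone fixes its rays, and is the identity. It follows that $\CC(B)=\CC(V)$, and that $B\to V\to Y$ is the Stein factorization. By adjunction $-K_B=L|_B$. Thus $-K_V$ is the pull-back of $L_Y$, and $V$ is the anticanonical model of the weak Fano manifold $B$.

\subsection{The angle constraint as a growth condition}

Over $\CC(V)$ the torus of the generic fiber splits, and its open orbit has a rational point by Hilbert's Theorem 90. Hence there is a section $\tau\in H^0(Y,pL_Y)$ with the following properties. The set $V^\circ=\{\tau\ne0\}\subset V$ is smooth, \'etale over $Y$, and isomorphic to its preimage in $B$; and $X\times_YV^\circ\cong V^\circ\times F$, compatibly with the boundaries. The group $\Gamma$ acts freely on
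$$
\widetilde X=V^\circ\times(\CC^\star)^k\ni(q,w),
$$
and the quotient is Zariski open in $X$. On $w$ it acts by its monomial action, followed by multiplication by units of $V^\circ$.

Let $\Log w=(\log|w_a|^2)_a$, and set
$$
\xi=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma^{-1}\big((\Log w)\circ\gamma\big),\qquad t=\Lambda_j\xi .
$$
Both maps are $\Gamma$-equivariant. The components of $\xi-\Log w$ are multiples of logarithms of moduli of units on $V^\circ$. So, after multiplying $w$ locally by holomorphic units on $V^\circ$, we have $t=\zeta+\bar\zeta$ with $\zeta=\Lambda_j\log w$. The vector $\zeta$ is well defined up to imaginary constants. Note that $\|\Lambda_j\|\le C|\be|$ by \eqref{P}.

Fix a Fubini--Study weight $\psi_0$ on $L_Y$ and a Fubini--Study form $\om_V$ on $V$. Put $\ell=p\psi_0-\log|\tau|^2$, and write $h_P$ for the support function of $P$.

\begin{lemma}
After replacing $\tau$ by a small multiple of a fixed power, $\ell\ge1$, and on $\widetilde X$
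\begin{align}
|\Phi-\psi_0-h_{P_j}(t)|&\le|\be|\,\ell+C_j,\label{growth}\\
\tr_\om\big(\om_V+\ddc|t|^2\big)&\le C_j\,e^{C(\ell+|t|)}.\label{trace}
\end{align}
\end{lemma}

\begin{proof}
Scale $\tau$ so that $\ell\ge1$, and measure the $s_i$ with fixed smooth metrics. The unit polydiscs of the toric charts cover $F$. On such a polydisc, with coordinates $x_a$ and angles $\be_a$, we have $h_{P_\be}(\Log w)=-\sum\be_a\log|x_a|^2$. Over $V^\circ$, the coordinate $x_a$ and the corresponding $s_i$ differ by an algebraic unit. The logarithm of its modulus is $O(\ell)$ by the \L ojasiewicz inequality. Likewise $\xi-\Log w=O(\ell)$. Since $h_{P_\be}$ is $C|\be|$-Lipschitz and $h_{P_j}(t)=h_{P_\be}(\xi)$,
$$
\big|h_{P_j}(t)+\textstyle\sum\be_i\log|s_i|^2\big|\le C|\be|\,\ell .
$$
Passing to a power of $\tau$ makes $C=1$, which gives \eqref{growth}.

The edge condition implies that $\om$ dominates $C_j^{-1}\prod|s_i|^{2\be_i}$ times a fixed Hermitian metric on $T_X(-\log D)$. The forms $\partial\xi_a$, and algebraic one-forms on $V$, are algebraic sections of the pull-back of $\Omega^1_X(\log D)$ to $V^\circ\times F$. Their norms in the fixed metric are therefore at most $e^{C\ell}$. Together with the last display, this gives \eqref{trace}.
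\end{proof}

We will later translate $t$ by $\Gamma$-invariant constants. This changes only $C_j$. Note also that if $\Psi$ is a $\Gamma$-invariant psh weight on $\widetilde X$ with $\Psi\le\Phi+C_j$, then $\Psi-\Phi$ extends to an $\om$-psh function on $X$.

Let $\psi_\tau=\frac1p\log|\tau_j|^2$, where $\tau_j$ is a multiple of $\tau$ with $\sup(\psi_\tau-\Phi)=0$. Call a psh weight $u$ on $-K_{V^\circ}$ \emph{admissible} if $u\le\psi_0+|\be|\ell+C_j$. In that case
\begin{equation}\label{sharp}
u^\sharp:=(1-\epsilon)u+\epsilon\psi_\tau,\qquad\epsilon:=\frac{p|\be|}{1+p|\be|},
\end{equation}
is at most $\psi_0+C_j$, so it extends to a psh weight on $-K_V$.

\section{The Einstein constraint}\label{s:Ein}

Let $z$ be local coordinates on $V^\circ$, let $d\lambda=\prod\sqrt{-1}dz_a\wedge d\bar z_a$, and let $d\theta$ be the Haar probability measure of $(S^1)^k$. The form $dz\wedge\prod dw_a/w_a$ generates $K_X+D$ along the fibers. In the dual frame $\Phi$ is a function, and we normalize it so that
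$$
\mu=e^{-\Phi}\,d\lambda\,dt\,d\theta
$$
is a probability measure on $\widetilde X$. In the coordinates $(z,\zeta)$ the Einstein equation becomes
\begin{equation}\label{MA}
m!\,\det(\Phi_{a\bar b})=\kappa_j|P_j|\,e^{-\Phi}
\end{equation}
for some constant $\kappa_j$. Put $\kappa=(2\pi)^m(-K_V)^m$. Consider the psh weight
$$
\psi_0-|\be|\ell+\log\sum_xe^{\langle x,t\rangle},
$$
where $x$ runs over the vertices of $P_j$. It is $\Gamma$-invariant, and at most $\Phi+C_j$ by \eqref{growth}. So its Monge--Amp\`ere mass is at most that of $\Phi$, that is,
\begin{equation}\label{kappa}
\kappa_j\ge(1-p|\be|)^m\kappa .
\end{equation}

\subsection{Averaging over tori}

Let $\bPhi(q,t)=\int\Phi\,d\theta$. This is a smooth strictly psh weight. By \eqref{growth}, $\nabla_t\bPhi(q,\cdot)$ is a diffeomorphism onto $\operatorname{int}P_j$, and $\bPhi(\cdot,0)$ is admissible. The idea of comparing a potential with its torus average comes from Y.~Li's work on the SYZ conjecture \cite{Li}.

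\begin{lemma}\label{average}
We have $\Phi\le\bPhi+C|\be|$ and $\int|e^{\bPhi-\Phi}-1|\,d\theta\le C|\be|$ everywhere.
\end{lemma}

\begin{proof}
Fix $q$ and average over one circle at a time. At each step we have a subharmonic function $u$ on $\CC^\star$ that is asymptotically linear in $\log|w|^2$ at both ends, up to a bounded term. Its Riesz measure $\mathfrak m$ has mass $\delta\le C|\be|$. If $\bar u$ denotes the circle average, the Riesz formula gives
$$
(u-\bar u)(w)=\int\log\frac{|1-w/a|^2}{\max(1,|w/a|^2)}\,d\mathfrak m(a).
$$
The kernel is at most $\log4$, so $u\le\bar u+C\delta$. The function $|1-w|^{-1/2}\max(1,|w|)^{1/2}$ has bounded circle averages. By Jensen's inequality, so does $e^{(\bar u-u)/4\delta}$. By H\"older's inequality, the circle averages of $e^{\bar u-u}$ are then at most $C^{4\delta}$. After $k$ steps we obtain $e^{\bPhi-\Phi}\ge1-C|\be|$ and $\int e^{\bPhi-\Phi}d\theta\le1+C|\be|$, which imply the lemma.
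\end{proof}

Since $\log\det$ is concave, averaging the logarithm of \eqref{MA} gives
\begin{equation}\label{sub}
m!\,\det Q\cdot\det D_t^2\bPhi\ge\kappa_j|P_j|\,e^{-\bPhi},\qquad
Q:=\bPhi_{z\bar z}-\bPhi_{zt}(D^2_t\bPhi)^{-1}\bPhi_{t\bar z}>0 .
\end{equation}

\subsection{Integrating along the fibers}

Define a weight $\chi$ on $-K_{V^\circ}$, a $\Gamma$-invariant measure $\nu$, and a function $G$ by
$$
\nu=e^{-\chi}=\int_{\RR^k}e^{-\bPhi}dt,\qquad G=\bPhi-\chi .
$$
By Lemma \ref{average}, $\nu$ is within $C|\be|$, in total variation, of the push-forward of $\mu$. Each $q\in V^\circ$ gives two probability densities on $\RR^k$,
$$
\rho=e^{-G},\qquad \rho'=\det D_t^2G/|P_j| .
$$
Since $G$ is uniformly Lipschitz in $t$, we have $G\ge-C$.

\begin{proposition}\label{key}
The weight $\chi$ is admissible, $\kappa_j=\kappa+O(|\be|)$, and
$$
\int_{V^\circ}\|\rho-\rho'\|^2_{L^1(\RR^k)}\,d\nu\le C|\be| .
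$$
\end{proposition}

\begin{proof}
For $R\ge1$ let $e^{-\chi_R}=\int_{|t|<R}e^{-\bPhi}dt$, and let $\rho_R=e^{\chi_R-\bPhi}$ on $\{|t|<R\}$. The Brascamp--Lieb inequality \cite{BL} states that
$$
\Var_{\rho_R}h\le\int\langle(D_t^2\bPhi)^{-1}\nabla h,\overline{\nabla h}\rangle\,\rho_R\,dt .
$$
Apply it to $h=\bPhi_v$, where $v$ is a $(1,0)$-vector on $V^\circ$. We get
$$
(\chi_R)_{v\bar v}=\int\bPhi_{v\bar v}\,\rho_R\,dt-\Var_{\rho_R}\bPhi_v\ge\int Q_{v\bar v}\,\rho_R\,dt .
$$
So $\chi_R$ is psh. It is admissible because $\chi_R\le\bPhi(\cdot,0)+C$, and hence so is its decreasing limit $\chi$. Concavity of $\det^{1/m}$ and \eqref{sub} give
$$
(\ddc\chi_R)^m\ge\kappa_j\,e^{-\chi_R}\Big(\int_{|t|<R}(\rho_R/\rho')^{1/m}\rho_R\,dt\Big)^m .
$$
By \eqref{sharp}, the left-hand side has mass at most $(1+p|\be|)^m\kappa$. On the other hand, the inequalities of Jensen and Pinsker give
$$
\Big(\int(\rho/\rho')^{1/m}\rho\,dt\Big)^m\ge\exp\int\rho\log\frac\rho{\rho'}\,dt\ge1+\tfrac12\|\rho-\rho'\|^2_{L^1}.
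$$
Letting $R\to\infty$ and using Fatou's lemma,
$$
\kappa_j\int\big(1+\tfrac12\|\rho-\rho'\|^2_{L^1}\big)\,d\nu\le(1+p|\be|)^m\kappa .
$$
The proposition now follows from \eqref{kappa} and $\nu(V^\circ)\ge1-C|\be|$.
\end{proof}

The lower bound on $\ddc\chi_R$ is the torus-invariant case of Berndtsson's curvature inequality for direct images \cite{Bo09}. For a related use of determinants of such curvatures, see \cite{Fi}.

\subsection{Solving the equation on the fibers}

If $P$ has barycenter $0$, then \eqref{f} has a smooth strictly convex solution \cite{WZ,BB}. Up to translation, it is the only finite convex function whose gradient pushes $e^{-f}dt$ forward to the uniform probability measure on $P$ \cite{CK}. In particular, $f$ is $\Gamma$-invariant. The next lemma is a variant of the stability of moment measures \cite{Kl}.

\begin{lemma}\label{fiber}
Suppose that $\|\rho-\rho'\|_{L^1}\to0$ at points $q_j\in V^\circ$. Let $t_*(q)$ denote the minimum point of $G(q,\cdot)$. Then $P$ has barycenter $0$, and
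\begin{equation}\label{good}
G(q_j,t_*(q_j)+s)\to f(s)\ \hbox{ locally uniformly},\qquad G(q_j,t_*(q_j)+s)\ge c|s|-C .
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $t_*=0$. The gradient $\nabla G$ is uniformly bounded, and it pushes $\rho'dt$ forward to the uniform measure on $P_j$. Since $\int\nabla G\,\rho\,dt=0$, the barycenter of $P$ is $0$. For the same reason, $\int\langle\nabla G,y\rangle_+\rho\,dt\ge c$ for all unit vectors $y$.

Suppose $G(Ry)\le G(0)+1$. By convexity, $R\langle\nabla G(t),y\rangle_+\le1+\langle\nabla G(t),t\rangle$ for all $t$. Integrating against $\rho$ gives $cR\le1+k$. Hence $c|t|-1\le G(t)-G(0)\le C|t|$. As $\int\rho\,dt=1$, the value $G(0)$ is bounded. Any locally uniform limit of $G$ attains its minimum at $0$ and has the uniform measure on $P$ as its moment measure. So it equals $f$.
\end{proof}

Let $\mathcal G_j=\{q:\|\rho-\rho'\|_{L^1}\le|\be|^{1/4}\}$. By Proposition \ref{key}, $\nu_j(\mathcal G_j)\to1$. Thus $P$ has barycenter $0$, the $P_j$ contain a fixed ball about $0$, and \eqref{good} holds uniformly on $\mathcal G_j$.

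\section{Degenerating the base}\label{s:base}

The measures $\nu_j$ may concentrate on $V$. In this section we re-embed $V$ so that they do not. Call a sequence of functions $h_j$ on $V^\circ$ \emph{tight} if $\limsup_j\nu_j\{|h_j|>M\}\to0$ as $M\to\infty$. We use the same term on $\widetilde X$, with $\mu_j$ in place of $\nu_j$.

\subsection{Metrics of nonnegative Ricci curvature}

\begin{lemma}\label{smooth}
The sequence $\psi_\tau-\chi$ is tight. There are smooth psh weights $\hat\chi_j$ on $-K_B$ such that the $\hat\nu_j=e^{-\hat\chi_j}$ are probability measures and $\hat\nu_j-\nu_j\to0$ in total variation.
\end{lemma}

\begin{proof}
Let $v=\psi_\tau-\Phi\le0$, with torus average $\bar v$, and let $h=\psi_\tau-\chi$. For every $t$ we have $h=\bar v+G$. So $h\le\min_tG\le C$ on $\mathcal G_j$, and $h\ge\bar v-C$ everywhere. By Jensen's inequality and Lemma \ref{alpha},
$$
\int e^{-\alpha h}d\nu\le C\int e^{-\alpha\bar v-\bPhi}d\lambda\,dt\le C\int e^{-\alpha v}d\mu\le C .
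$$
Thus $h$ is tight. Moreover, $e^{-\epsilon h}$ tends to $1$ in measure and is bounded in $L^2(\nu)$. Hence $e^{-\chi^\sharp}-\nu=(e^{-\epsilon h}-1)\nu$ tends to zero in total variation. Since $-K_V$ is ample, $\chi^\sharp$ is a decreasing limit of smooth psh weights \cite{CGZ}. Take one far enough along, pull it back to $B$, and normalize its mass.
\end{proof}

Fix an ample line bundle $H$ on $B$. By Yau's theorem there is a K\"ahler metric $\hat\om_j\in2\pi c_1(H)$ whose normalized volume form is $\hat\nu_j$. Its Ricci form is $\ddc\hat\chi_j\ge0$. Since $-K_B$ is big, there is a nonzero $\sigma\in H^0(B,-lK_B-H)$ for some $l$.

\begin{lemma}\label{diam}
The diameter of $(B,\hat\om_j)$ is bounded.
\end{lemma}

\begin{proof}
Write $\hat\om=\ddc\hat\varphi$. The psh weight $\hat\varphi+\log|\sigma|^2$ on $-lK_B$ descends to $V$. The sum of its $\Gamma$-translates descends to $Y$, and so gives a closed positive current on $X$ in the class $2\pi l|\Gamma|c_1(L)$. On $\widetilde X$ this current dominates $\sum\gamma^*\hat\om$. Therefore
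$$
\int\sum_\gamma\tr_\om\gamma^*\hat\om\;d\mu\le C\,\frac{L\cdot L_\be^{n-1}}{L_\be^n}\le C .
$$
Let $\hat d$ be the distance of $\hat\om$, and fix any $q_0\in B$. Apply Lemma \ref{alpha}(i) to the $\Gamma$-invariant function $\min_\gamma\hat d(q_0,\gamma q)$. Its variance is bounded. By Chebyshev's inequality and the invariance of $\nu$, there is an $R\ge0$ such that the annulus $\{|\hat d(q_0,\cdot)-R|\le C\}$ has $\hat\nu$-measure at least $1/(3|\Gamma|)$.

If $R>C$, the Bishop--Gromov inequality bounds this measure by $1-\big(\frac{R-C}{R+C}\big)^{2m}$. So $R$ is bounded. Thus every ball of a certain fixed radius has measure at least $1/(3|\Gamma|)$, which bounds the diameter.
\end{proof}

\subsection{The limiting Fano variety}

Suppose that subvarieties of $\PP^N$ converge in the Hilbert scheme. Near a smooth point of the limit, a linear projection gives holomorphic coordinates on all of them. Convergence of weights, sections and tensors always refers to such coordinates.

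\begin{proposition}\label{base}
Along a subsequence, and for all sufficiently divisible $r$, there are embeddings $V\cong V_j\subset\PP^N$ by $|-rK_V|$ with the following properties.

{\rm(i)} The $V_j$ converge, as fibers of a $\QQ$-Gorenstein family, to a klt Fano variety $V_\infty$ embedded by $|-rK_{V_\infty}|$.

{\rm(ii)} The $\nu_j$ converge weakly to a probability measure $\nu_\infty$ that charges no proper subvariety of $V_\infty$.

{\rm(iii)} For any psh weights $u_j$ on $-K_V$, there are constants $c_j$ such that $u_j-\chi_j-c_j$ is tight. If $u_j-\chi_j$ is tight, then a subsequence of $u_j$ converges in $L^1_{\rm loc}(V_\infty^{\reg})$ to a psh weight on $-K_{V_\infty}$.

{\rm(iv)} The group $\Gamma$ acts on all the $V_j$, and faithfully on $V_\infty$, through a single unitary representation.
\end{proposition}

\begin{proof}
\emph{Step 1: a normal limit of $B$.}
We use the theorem of Liu--Sz\'ekelyhidi \cite[Theorems 1.1 and 1.2]{LS}, which extends \cite{DS}. It concerns polarized K\"ahler manifolds with uniform lower bounds on Ricci curvature and volume, and a uniform upper bound on diameter. For a fixed power of the polarization, the Bergman kernels are uniformly bounded below, and the embeddings by $L^2$-orthonormal bases subconverge to a normal variety. By the gradient estimate for holomorphic sections, these embeddings are uniformly Lipschitz.

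By Lemma \ref{diam}, the theorem applies to $\hat\om_j$. After replacing $H$, $l$ and $\sigma$ by multiples and powers, we obtain embeddings $B\cong B_j$ by $|H|$ that converge to a normal variety $W$, with
\begin{equation}\label{lower}
e^{-\hat\chi_j}\ge c\,\om_{\FS}^m .
\end{equation}
So the $\hat\chi_j$ are locally bounded above on $W^{\reg}$. Since $\int e^{-\hat\chi_j}=1$, we may assume that $\hat\chi_j\to\hat\chi_\infty$ in $L^1_{\rm loc}(W^{\reg})$, with $\int e^{-\hat\chi_\infty}\le1$.

The Green functions of $\hat\om_j$ are uniformly bounded in $L^1$. If $u,u'$ are psh weights on a fixed line bundle, then $\Delta(u-u')$ has bounded total variation. Hence
\begin{equation}\label{osc}
\inf_{a\in\RR}\int|u-u'-a|\,d\hat\nu_j\le C .
\end{equation}
We draw three consequences from \eqref{lower} and \eqref{osc}.

(a) Let $Q$ be a homogeneous polynomial that does not vanish identically on $W$. Then $\log|Q|_{\FS}$ is bounded on a set of definite measure, so it is bounded in $L^1(\hat\nu_j)$. Thus a weak limit of $\hat\nu_j$ charges no proper subvariety of $W$.

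(b) For psh weights $u_j$ on $-K_B$, there are constants $c_j$ such that $u_j-\hat\chi_j-c_j$ is bounded in $L^1(\hat\nu_j)$. Then $u_j-c_j$ is bounded in $L^1_{\rm loc}(W^{\reg})$. By Lemma \ref{smooth}, $\hat\chi_j-\chi_j\to0$ in measure, so $u_j-\chi_j-c_j$ is tight.

(c) Compare $\log|\sigma|^2+\psi_{\FS}$ with $l\hat\chi_j$. It follows that suitable multiples $\sigma_j$ of $\sigma$ subconverge on $W^{\reg}$ to a section $\sigma_\infty\ne0$.

\smallskip
\emph{Step 2: a klt anticanonical divisor on $W$.}
Fix a large integer $d$. Let $\{\eta_{a}\}$ be an orthonormal basis of $H^0(B_j,K_B+(m+1)H-dK_B)$ for the weight $\phi_j=(m+1)\psi_{\FS}+d\hat\chi_j$. We apply the Ohsawa--Takegoshi--Manivel theorem \cite[Theorem 4.1]{De} to extend from a point, cut out by $m$ linear forms with orthonormal differentials there. This gives
$$
\sum|\eta_{a}|^2e^{-\phi_j}\ge c(m)\,\om_{\FS}^m .
$$
The $\eta_a$ are locally bounded on $W^{\reg}$, because $\phi_j$ is locally bounded above. So the sections $\eta_a\sigma_j^{m+1}$ of $-d'K_B$, where $d'=d-1+(m+1)l$, subconverge to sections $\varsigma_a$ on $W^{\reg}$. Almost everywhere,
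$$
\sum|\varsigma_a|^2\ge c\,e^{d\hat\chi_\infty}\,\Theta,\qquad\Theta=|\sigma_\infty|^{2(m+1)}e^{(m+1)\psi_{\FS}}\om_{\FS}^m .
$$

Now work in local coordinates on a resolution of $W$. There $\om_{\FS}^m\ge c|J|^2d\lambda$ for a holomorphic function $J\not\equiv0$. Consequently $\Theta$ dominates the squared modulus of a nonzero meromorphic function that is independent of $d$. By \eqref{lower}, $\hat\chi_\infty+\log|J|^2$ extends to a psh function $\phi$, and $|J|^2e^{-\phi}$ is integrable. By the strong openness theorem \cite{GZ}, so is $|J|^2e^{-(1+\delta)\phi}$ for some $\delta>0$. Hence $e^{-\hat\chi_\infty}\in L^{1+\delta}$. For $d$ large, H\"older's inequality now gives $\int_W(\sum|\varsigma_a|^2)^{-1/d'}<\infty$.

Averaging over the unit sphere of coefficients, we find a linear combination $\varsigma$ of the $\varsigma_a$ with $\int_W|\varsigma|^{-2/d'}<\infty$. This means that $(W,\frac1{d'}\dv\varsigma)$ is klt. By construction, $\varsigma$ is a limit of sections $\varsigma^{(j)}\in H^0(B_j,-d'K_B)$.

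\smallskip
\emph{Step 3: an algebraic family.}
View the triples $(B_j,\dv\sigma_j,\dv\varsigma^{(j)})$ as points of a product of Hilbert schemes. Pass to a subsequence whose Zariski closure is minimal, and let $T$ be a resolution of this closure. We get points $o_j\to o$ of $T$ that eventually leave every proper closed subset. We shrink $T$ around $o$ freely.

Let $\cW\to T$ be the universal family. It is flat, with normal integral fibers and central fiber $W$. It carries effective divisors $\mathcal E$ and $d'\Delta$ that contain no fiber, and restrict to $\dv\sigma_j$ and $\dv\varsigma^{(j)}$ over $o_j$. We have
\begin{equation}\label{rel}
-lK_{\cW}\sim H+\mathcal E,\qquad d'(K_{\cW}+\Delta)\sim0 .
\end{equation}
Indeed, these relations hold on a dense set of fibers, hence on the generic fiber, and vertical divisors are pulled back from $T$. By continuity, $\Delta|_W=\frac1{d'}\dv\varsigma$.

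Choose a flag $T=T_0\supset T_1\supset\dots\supset\{o\}$, in which each term is a smooth divisor in the previous one. Let $(\cW_i,\Delta_i)$ be the restriction of $(\cW,\Delta)$ over $T_i$. Starting from $W$, inversion of adjunction \cite[Theorem 5.50]{KM} shows successively that each $(\cW_i,\Delta_i+\cW_{i+1})$ is plt. In particular, $(\cW,\Delta)$ is klt.

By \eqref{rel}, $\Delta$ is big over $T$. On a small $\QQ$-factorialization, the klt pair with boundary $(1+\delta)\Delta$, for small $\delta>0$, has a log canonical model $\cV\to T$ \cite{BCHM}. This is the relative anticanonical model of $\cW$. So $-K_{\cV}$ is relatively ample, and the fiber over $o_j$ is $V$ for large $j$. Since $H$ is relatively very ample, \eqref{rel} also shows that $\cW\dashrightarrow\cV$ is an open immersion on $\cW^{\reg}\setminus\mathcal E$.

\smallskip
\emph{Step 4: the central fiber.}
Let $\cV_i$ be the scheme-theoretic preimage of $T_i$. We claim that $\cV_i$ is a normal variety, and carries an effective $\Delta_i'$ for which it is crepant birational to $(\cW_i,\Delta_i)$ over $T_i$. For $i=0$ this follows from \eqref{rel}.

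Assume the claim for $i$. Then $(\cV_i,\Delta_i'+\cV_{i+1})$ is crepant birational to $(\cW_i,\Delta_i+\cW_{i+1})$. So the only divisor over it with non-positive log discrepancy is $\cW_{i+1}$, whose log discrepancy is zero. Hence the Cartier divisor $\cV_{i+1}$ is prime and is the birational transform of $\cW_{i+1}$, and the pair is plt. Then $\cV_{i+1}$ is normal \cite[Proposition 5.51]{KM}, and adjunction gives the claim for $i+1$.

Thus the central fiber $V_\infty$ is a klt Fano variety. It is cut out by a regular sequence, so $\cV\to T$ is flat near $o$. By Kawamata--Viehweg vanishing, a frame of the direct image of $-rK_{\cV}$ gives embeddings satisfying (i).

The families $\cW$ and $\cV$ agree near $U=W^{\reg}\setminus\mathcal E$, which is dense in both $W$ and $V_\infty$. So (ii) follows from (a) and Lemma \ref{smooth}. The first part of (iii) is (b). If $u_j-\chi_j$ is tight, then the $c_j$ in (b) are bounded, so $u_j$ is bounded in $L^1_{\rm loc}(U)$. Apply the maximum principle on small analytic discs with boundary in $U$. It shows that $u_j$ is locally bounded above on $V_\infty^{\reg}$. Hence $u_j$ subconverges there, and the limit extends to $V_\infty$ by normality.

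\smallskip
\emph{Step 5: the group action.}
Let $A_j(\gamma)\in GL(N+1,\CC)$ be the natural action of $\gamma\in\Gamma$ in the $j$-th embedding. Let $A$ be a limit of $A_j(\gamma)/\|A_j(\gamma)\|$. By (ii), $\nu_\infty$ charges no proper linear subspace. Since $A_j(\gamma)$ preserves $\nu_j$, we get $A_*\nu_\infty=\nu_\infty$, and so $A$ is invertible. (This is Furstenberg's argument.) As $|\det A_j(\gamma)|=1$, the representations $A_j$ subconverge to a representation $A_\infty$. The matrices $|\Gamma|^{-1}\sum_\gamma A_\infty(\gamma)A_j(\gamma)^{-1}$ tend to the identity and conjugate $A_j$ to $A_\infty$. Applying them, and then one fixed change of basis, gives (iv).
\end{proof}

\section{Small angle limits}\label{s:lim}

We now prove Theorem \ref{main}. We pass to subsequences freely, and show in \S\ref{ss:id} that the limit space does not depend on them.

\subsection{Smooth convergence}

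By Lemma \ref{smooth} and Proposition \ref{base}(iii), the sections $\tau_j$ converge on $V_\infty^{\reg}$ to some $\tau_\infty\ne0$. Let $\Omega\subset V_\infty^{\reg}$ be the set where $\tau_\infty\ne0$ and $\Gamma$ acts freely. For large $j$, any compact subset of $\Omega$ corresponds to a subset of $V^\circ$. By \eqref{sharp}, Proposition \ref{base}(iii) also applies to admissible weights. Their convergence then takes place in $L^1_{\rm loc}(\Omega)$, and the limit is still a psh weight on all of $V_\infty$. In particular, $\chi_j\to\chi_\infty$.

\begin{lemma}\label{center}
After translating $t$ by $\Gamma$-invariant constants, $t_*$ and $t$ are tight, and $\Phi$ is locally uniformly bounded above over $\Omega\times\RR^k$.
\end{lemma}

\begin{proof}
For small $x\in\RR^k$ let $u^x=\inf_t(\bPhi-\langle x,t\rangle)$. This weight is psh by Kiselman's minimum principle, and admissible because $u^x\le\bPhi(\cdot,0)$. By \eqref{good}, uniformly on $\mathcal G_j$,
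\begin{equation}\label{ux}
u^x-\chi+\langle x,t_*\rangle\longrightarrow\inf_s\big(f(s)-\langle x,s\rangle\big).
\end{equation}
Let $x$ run over a basis. Proposition \ref{base}(iii) then gives $a_j\in\RR^k$ such that $t_*-a_j$ is tight. Since $t_*$ is equivariant and $\nu$ is invariant, we may replace $a_j$ by its $\Gamma$-average. We translate $t$ so that $a_j=0$.

Now \eqref{good} and Lemma \ref{average} show that $t$ is tight, and that $\bPhi(\cdot,0)-\chi=G(\cdot,0)$ is tight. So $\bPhi(\cdot,0)$ is locally bounded above on $\Omega$. Finally, $\Phi\le\bPhi(\cdot,0)+C|t|+1$.
\end{proof}

\begin{lemma}\label{C2}
In the coordinates $(z,\zeta)$, $\Phi$ is bounded in $C^\infty_{\rm loc}(\Omega\times\CC^k)$ and is locally uniformly strictly psh.
\end{lemma}

\begin{proof}
We use the Chern--Lu inequality, as in \cite{JMR}, together with Tsuji's barrier trick. Let $\psi_j$ be the Fubini--Study weight on $-K_{V_j}$, normalized so that $\psi_j-\chi_j$ is tight. It is bounded in $L^1_{\rm loc}$ and its curvature converges, so it is locally bounded on $\Omega$. Put
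$$
\Psi=\psi_j+c\sum_a\log\cosh t_a,\qquad\eta=\ddc\Psi,\qquad v=\tfrac12(\Psi+\psi_\tau)-\Phi,
$$
where $c$ is so small that $\Psi-\psi_j\le h_{P_j}(t)$. By \eqref{growth},
\begin{equation}\label{barrier}
v\le C_j-c'(\ell+|t|)
\end{equation}
with $c'>0$ independent of $j$.

Hence $v'=\max_\gamma v\circ\gamma$ is $\om$-psh on $X$. By Lemma \ref{alpha}(ii), $v'\ge\sup v'-C$ on a set of measure at least $1/2$. On the other hand,
$$
v=\tfrac12(\Psi-\chi)+\tfrac12(\psi_\tau-\chi)-G+(\bPhi-\Phi).
$$
Here $G\ge-C$ and the other terms are tight. So $v'\le C$ on a set of measure greater than $1/2$. It follows that $\sup v\le C$.

Locally, $\eta$ is the product of a submanifold of $(\PP^N,\frac1r\om_{\FS})$ with $k$ surfaces of fixed constant curvature. Its bisectional curvature is therefore uniformly bounded above. Since $\Ric\om>0$,
$$
\tr_\om\ddc\log\tr_\om\eta\ge-C\tr_\om\eta,\qquad\tr_\om\ddc v=\tfrac12\tr_\om\eta-n .
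$$
For a large constant $C'$ independent of $j$, \eqref{trace} and \eqref{barrier} show that $\log\tr_\om\eta+C'v$ attains its maximum on $\widetilde X$. At the maximum point $\tr_\om\eta\le C$. Since $\sup v\le C$, we get $\tr_\om\eta\le Ce^{-C'v}$ everywhere.

Over a compact subset of $\Omega\times\RR^k$, Lemma \ref{center} gives $v\ge-C$, while $v\le C$ gives $\Phi\ge-C$. So $|\Phi|\le C$ and $\om\ge c\eta$ there, and \eqref{MA} gives $\om\le C\eta$. The Evans--Krylov and Schauder estimates finish the proof.
\end{proof}

\begin{proposition}\label{limit}
The weight $\chi_\infty$ is bounded, and $\om_\infty=\ddc\chi_\infty$ is a $\Gamma$-invariant K\"ahler--Einstein metric on $V_\infty$. After one more translation of $t$, $\Phi\to\chi_\infty+f(t)$ in $C^\infty_{\rm loc}(\Omega\times\CC^k)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{C2} and \ref{average}, $\Phi$ and $\bPhi$ converge smoothly to the same strictly psh weight $\Phi_\infty(q,t)$. On compact subsets of $\Omega$ we have $\nu_j\ge c\,d\lambda$. So we may assume that almost every point of $\Omega$ lies in $\mathcal G_j$ for all large $j$. We may also assume that $\chi_j$ and $u_j^x$ converge almost everywhere, where $\pm x$ runs over a basis of small vectors. By \eqref{ux} and \eqref{good}, $t_*$ converges almost everywhere to a map $t_\infty$, and
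\begin{equation}\label{shape}
\Phi_\infty=\chi_\infty(q)+f(t-t_\infty(q)),\qquad
\langle x,t_\infty\rangle=\chi_\infty-u^x_\infty+\hbox{const}.
\end{equation}
The identity $\det D^2_t\Phi_\infty=|P|e^{\chi_\infty-\Phi_\infty}$ shows that $\chi_\infty$ is smooth on $\Omega$. Then $t_\infty$ is locally bounded, and $\nabla f(-t_\infty)=\nabla_t\Phi_\infty(\cdot,0)$ shows that it is smooth too.

Insert \eqref{shape} into the limit of \eqref{MA}. We find
$$
\big(\ddc\chi_\infty-\langle y,\ddc t_\infty\rangle\big)^m=\kappa\,e^{-\chi_\infty}\qquad\hbox{for all }y=\nabla f(t-t_\infty)\in\operatorname{int}P,
$$
and the forms in parentheses are positive. The right-hand side does not depend on $y$, while $\log\det$ is strictly concave. Hence $\ddc t_\infty=0$ and $(\ddc\chi_\infty)^m=\kappa e^{-\chi_\infty}$ on $\Omega$.

By Proposition \ref{base}(ii) and the tightness of $t$, no mass of $\mu_j$ escapes from $\Omega\times\RR^k$. So $\int_\Omega e^{-\chi_\infty}=1$. Since $\kappa=(2\pi)^m(-K_{V_\infty})^m$, the weight $\chi_\infty$ has full Monge--Amp\`ere mass and solves the K\"ahler--Einstein equation on $V_\infty$. By \cite[\S\S1,\,3]{BBEGZ}, such a solution is continuous, and smooth on $V_\infty^{\reg}$. It is invariant because each $\chi_j$ is.

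The psh weights $u_\infty^{\pm x}$ are bounded above on $V_\infty$. By \eqref{shape}, $t_\infty$ is therefore bounded. A bounded pluriharmonic function on a quasi-projective manifold is constant. So $t_\infty$ is a constant, $\Gamma$-invariant by equivariance, and we translate it to $0$.
\end{proof}

This gives the smooth convergence in the third statement of Theorem \ref{main}. The cylindrical limits follow on substituting $z=z_0+|\be|z'$ and $\zeta=\zeta_0+|\be|\log w$.

\subsection{Identifying the base}\label{ss:id}

The K\"ahler--Einstein variety $V_\infty$ is K-polystable \cite{Be}. We use the following facts from the theory of K-moduli \cite{Xu}. K-semistability is open in $\QQ$-Gorenstein families. For $r$ sufficiently divisible, the $r$-anticanonically embedded K-semistable Fano varieties of given dimension and volume form a locally closed subset of the Hilbert scheme. This set has a good quotient by $PGL(N+1)$, and its closed orbits correspond to the K-polystable varieties.

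By openness, $V$ is K-semistable. By Proposition \ref{base}(iv), the $V_j$ lie in a single orbit of the centralizer of $\Gamma$, which is a reductive group, and $V_\infty$ lies in the closure of this orbit. The orbit of $V_\infty$ under the centralizer is closed, because its $PGL(N+1)$-orbit is closed \cite{Lu}. The fibers of a good quotient are affine, so the orbit closure contains exactly one closed orbit. Thus $V_\infty$ with its $\Gamma$-action depends only on $(V,\Gamma)$. It is the equivariant K-polystable degeneration of $V$, and it equals $V$ if $V$ is K-polystable.

The geodesic joining two K\"ahler--Einstein metrics on $V_\infty$ is induced by a holomorphic gradient vector field \cite{Bo}, \cite[\S5]{BBEGZ}. If both metrics are $\Gamma$-invariant, then so are the geodesic and the vector field. Hence $\om_\infty$ is unique up to automorphisms commuting with $\Gamma$. This proves the first statement of Theorem \ref{main}. It also shows that the space in the second statement is independent of the subsequence.

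\subsection{Gromov--Hausdorff convergence}

By Lemma \ref{alpha}, a subsequence of $(X,\om_j,\mu_j)$ converges to a compact $\mathrm{RCD}(1,2n)$ space $(Z,d_Z,\mu_Z)$. Consider the connected Riemannian manifold
$$
\mathcal R=(\Omega\times\RR^k)/\Gamma,\qquad g_{\mathcal R}=g_\infty+\tfrac12D^2f,
$$
with the probability measure induced by $e^{-\chi_\infty}\otimes e^{-f}dt$.

Nearest point projection in $\PP^N$ identifies compact subsets of $\Omega$ equivariantly with subsets of $V_j$. So for any compact $K\subset\mathcal R$ and large $j$, the map $(q,t)$ makes a subset of $X$ into a torus bundle over $K$. By Proposition \ref{limit}, the metric on this bundle is
$$
(1+o(1))\Big(g_{\mathcal R}+2\sum f_{ab}\,d\operatorname{Im}\zeta_a\,d\operatorname{Im}\zeta_b\Big).
$$
The tori have diameter $O(|\be|)$, and the push-forward of $\mu_j$ converges to the measure of $\mathcal R$. In the limit we obtain a $1$-Lipschitz, injective, measure preserving map $\mathcal R\to Z$. It takes small balls isometrically onto balls of $Z$. Its image is open and has full measure, so it is dense.

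It remains to show that $d_Z\ge d_{\mathcal R}$. There are compactly supported cut-off functions $\vartheta_R\to1$ on $\mathcal R$ whose energy tends to zero. On $\Omega$ they exist because $\chi_\infty$ is bounded. On $\RR^k$ we use functions of $f/R$, for which it suffices to note that
$$
\int_{\{f<2R\}}f^{ab}f_af_b\,\det D^2f\,dt=k\int_{\{f<2R\}}(2R-f)\det D^2f\,dt=O(R).
$$
Now fix $x\in\mathcal R$ and $M>0$, and let $h=\min(d_{\mathcal R}(x,\cdot),M)$. The functions $\vartheta_Rh$ are Lipschitz on $Z$. Letting $R\to\infty$ shows that $h\in W^{1,2}(Z)$ with $|\nabla h|\le1$. By the Sobolev-to-Lipschitz property of RCD spaces \cite{AGS}, $h$ is $1$-Lipschitz for $d_Z$.

Hence $Z$ is the completion of $\mathcal R$. Deleting a proper subvariety from $V_\infty^{\reg}$ does not change distances, so $Z$ is the space in the second statement. This concludes the proof of Theorem \ref{main}.\qed

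\subsection{Every K-semistable Fano manifold occurs}

\begin{proof}[Proof of Corollary \ref{converse}]
If a Fano manifold $V$ is a component of a smooth $D$, then $L|_V=-K_V$ is ample, so $m\ge n-1$. As in Corollary \ref{rankone}, Theorem \ref{main} applies, and $V$ is K-semistable.

Conversely, let $V$ be a K-semistable Fano manifold of dimension $m$. We use a logarithmic version of the Casagrande--Druel construction, whose K-stability without boundary is studied in \cite{CDF,Ma}. Take $M=-lK_V$ very ample and a smooth divisor $\Sigma=\{b=0\}\in|2M|$. Let $X$ be the closure of $\{xy=b\}\subset M\oplus M$ in the $\PP^2$-bundle compactifying $M\oplus M$. Then $X$ is smooth, its divisor at infinity $D$ consists of two disjoint copies of $V$, and $L=-\pi^*K_V$. The divisor $D+\pi^*M$ is free and $\pi$-ample. So $L_\be=L+\be D$ is ample for rational $\be\in(0,1/l)$.

The group $\CC^\star\rtimes\ZZ_2$ acts on $(X,D)$, scaling $x$ and $y$ inversely and exchanging them. Let $v$ be an invariant divisorial valuation, and let $v_0$ be its restriction to $\CC(V)$. Then $v(x)=v(y)=v_0(\Sigma)/2\ge0$. So $v$ is not centered on $D$, and it is determined by $v_0$, which is therefore divisorial. The pair $(X,D)$ is $\CC^\star$-equivariantly crepant birational to $V\times(\PP^1,0+\infty)$. Hence the log discrepancy of $v$ for $(X,(1-\be)D)$ is $A(v)=A_V(v_0)$.

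The weight spaces of $H^0(X,rL_\be)$ are $x^iH^0(V,-rK_V-iM)$ and $y^iH^0(V,-rK_V-iM)$, for $0\le i\le r\be$. Let $\bar u>0$ be the mean of $u\in[0,\be]$ with respect to $(1-lu)^mdu$. Then the expected vanishing order of $L_\be$ along $v$ is
$$
S(v)=\tfrac12\bar u\,v_0(\Sigma)+(1-l\bar u)S_V(v_0)\le\big(1-(l-\tfrac12)\bar u\big)A_V(v_0)<A(v).
$$
Here we used that $(V,\Sigma)$ is log canonical and that $S_V\le A_V$. By Zhuang's equivariant criterion \cite{Zh}, this strict inequality for all invariant $v$ implies that $(X,(1-\be)D)$ is K-polystable. So the pair has a K\"ahler--Einstein metric \cite{LXZ}, which is an edge metric by \cite{JMR,GP}.
\end{proof}

\end{document}
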